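\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\ee}{{\rm e}}
\newcommand{\dd}{{\rm d}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\cO}{{\cal O}}
\newcommand{\Op}{{\cal O}_\prec}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\erfc}{erfc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm-others}{Theorem}
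\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Edge universality and the curvature correction\\ for the Laughlin Coulomb gas: Ellipse Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar Coulomb gas with a quadratic potential at inverse temperature $\beta=6$. The droplet is an ellipse, the Gibbs measure is the square of a Laughlin wave function at filling $1/3$, and there is no determinantal structure. We prove that all correlation functions have a scaling limit at the boundary, that this limit is the same at every point of every ellipse, and that the first correction is the curvature times a universal function. We also prove that the density in the bulk is constant up to an error smaller than any power, and we obtain two terms of the expected number of particles outside the droplet. The proof starts from the recently established spectral gap of Haldane's pseudopotential.
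\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $n$ charges $z_1,\dots,z_n\in\CC$ repel each other logarithmically, and let them be held together by the potential
\[
V(z)=|z|^2-t\,{\rm Re}(z^2),\qquad 0\le t<1 .
\]
At inverse temperature $\beta$ their joint density with respect to the area measure $\dd A$ is proportional to
\begin{equation}\label{eq:gibbs}
\prod_{i<j}|z_i-z_j|^{\beta}\ \ee^{-N\sum_jV(z_j)} .
\end{equation}
For $\beta=2$ this is the eigenvalue law of a random normal matrix. For $\beta=6$ it is the law of the electrons in Laughlin's state \cite{laughlin} for the fractional quantum Hall effect at filling $1/3$.

We let $n$ and $N$ grow with $T=\beta n/(2N)$ fixed. Let $\rho_n^{(k)}$ be the $k$-point correlation function multiplied by $(\beta/2N)^k$, and let $\rho_n=\rho_n^{(1)}$. The density $\rho_n$ has mass $T$. It converges weakly to $1/\pi$ times the indicator of the {\em droplet}
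\[
K=\Big\{z\ \Big|\ \frac{1-t}{1+t}({\rm Re}\,z)^2+\frac{1+t}{1-t}({\rm Im}\,z)^2\le T\Big\}.
\]
Let $z_0\in\partial K$, let ${\bf n}$ be the outward unit normal there, and let $\kappa$ be the curvature. For $\beta=2$, Lee and Riser \cite{LR} proved an expansion that begins with
\begin{equation}\label{eq:LR}
\rho_n\Big(z_0+\frac{\xi\,{\bf n}}{\sqrt N}\Big)=\frac{\erfc(\sqrt2\,\xi)}{2\pi}+\frac{\kappa}{\sqrt N}\,\frac{(\xi^2-1)\,\ee^{-2\xi^2}}{3\sqrt{2\pi^3}}+\cO(N^{-1}),
\end{equation}
and they conjectured that the curvature term is universal.

\begin{remark}
At $\beta=2$ this is now well understood. The leading term goes back to \cite{FH}. Its universality was proved in \cite{HW}, and the curvature term was extended to general smooth simply connected droplets in \cite{ameur}, building on \cite{charlier}. All these proofs use the determinantal structure.

For general $\beta$, smooth linear statistics are asymptotically Gaussian \cite{BBNY,LS}, and the edge process has subsequential limits \cite{AT,thoma}. A fluid phase in the bulk has been constructed for small $\beta$ \cite{BL}. The edge profile has been studied by formal expansions and by simulation \cite{CFTW,CSA,ZW}. We know of no published proof that it converges for any $\beta\ne2$, even when $K$ is a disk.
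\end{remark}

Our main theorem says that the structure of \eqref{eq:LR} persists at $\beta=6$, for all correlation functions.

\begin{thm}\label{thm1}
Let $\beta=6$. For each $k\ge1$ there are continuous functions $F_k,G_k:\CC^k\to\RR$, independent of $t$, $T$ and $z_0$, with the following property. Given $0\le t<1$, $T>0$ and $\varepsilon>0$, there is $\tau>0$ such that
\begin{equation}\label{eq:main}
\rho_n^{(k)}\Big(z_0+\frac{\zeta_1{\bf n}}{\sqrt N},\dots,z_0+\frac{\zeta_k{\bf n}}{\sqrt N}\Big)
=F_k(\zeta)+\frac{\kappa}{\sqrt N}\,G_k(\zeta)+\cO(N^{-1+\varepsilon}),
\end{equation}
uniformly over $z_0\in\partial K$ and $|\zeta_j|\le N^\tau$. On the real line, $F_1-\pi^{-1}{\bf 1}_{\xi<0}$ and $G_1$ decay faster than any power, and
\begin{equation}\label{eq:sumrules}
\int_\RR\Big(F_1-\frac{{\bf 1}_{\xi<0}}{\pi}\Big)\dd\xi=0,\qquad
\int_\RR\xi\Big(F_1-\frac{{\bf 1}_{\xi<0}}{\pi}\Big)\dd\xi=-\frac1{8\pi},\qquad
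\int_\RR G_1\,\dd\xi=\frac1{8\pi}.
\end{equation}
\end{thm}

In particular the curvature term is not zero. Away from the boundary there are no corrections at any order. We write $\cO(N^{-\infty})$ for an error smaller than every power of $1/N$.

\begin{thm}\label{thm2}
Let $\beta=6$ and $\tau>0$. Uniformly over $\dist(z,\partial K)\ge N^{-1/2+\tau}$,
\[
\rho_n(z)=\pi^{-1}{\bf 1}_K(z)+\cO(N^{-\infty}).
\]
\end{thm}

The boundary layer also creates no field inside the droplet.

\begin{thm}\label{thm3}
Let $\beta=6$ and $\tau>0$. Uniformly over $z\in K$ with $\dist(z,\partial K)\ge N^{-1/2+\tau}$,
\[
\int_\CC\frac{\rho_n(w)-\pi^{-1}{\bf 1}_K(w)}{z-w}\,\dd A(w)=\cO(N^{-\infty}).
\]
\end{thm}

\begin{cor}\label{cor}
Let $\beta=6$. There are absolute constants $c_1>0$ and $c_0$ such that the expected number of particles outside $K$ is
$c_1|\partial K|\sqrt N+c_0+\cO(N^{-1/2+\varepsilon})$ for every $\varepsilon>0$. Here $|\partial K|$ is the perimeter.
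\end{cor}

The one deep result that we import is the spectral gap of Haldane's Hamiltonian, proved in the preprint \cite{gap} and stated in Section \ref{sec:def}. The gap does not by itself determine the edge, because every droplet and every edge excitation has energy zero. It only allows local observables to be projected onto the zero-energy space without loss of locality.

The rest of the argument takes place inside that space, where the circular droplet is the state of least angular momentum. In Section \ref{sec:bulk} we deduce from this that projected observables almost commute away from the edge. In Section \ref{sec:ellipse} we show that a locality-preserving unitary map takes the elliptic state to a circular one with excess angular momentum $N^{o(1)}$. This is the main step. An exact equation of Calogero type \cite{calogero} plays the role that Hermite's equation has in \cite{LR}. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{sec:cauchy}, and Theorem \ref{thm1} in Section \ref{sec:edge}. Section \ref{sec:disc} contains Corollary \ref{cor} and some comments. The guiding picture is Wen's chiral edge theory \cite{wen}; see also \cite{DRR}.

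\section{Definitions and basic facts}\label{sec:def}

From now on $\beta=6$ and we multiply all lengths by $\sqrt N$. The droplet, still called $K$, then has area $\pi R^2$ with $R=\sqrt{3n}$, and its curvature, still called $\kappa$, is of order $1/R$. We write $\dd w=\dd A(w)/\pi$ and $\av w=1+|w|$.

\subsection{Wave functions}

We use the fermionic Fock space over the entire functions in $L^2(\ee^{-|z|^2}\dd z)$. Let $c_l$ annihilate the orbital $z^l/\sqrt{l!}$, and let $c(w)$ annihilate $\ee^{\bar wz-|w|^2/2}$. The $k$-point function of a unit vector $\chi$, with respect to $\dd w$, is $\|c(w_1)\cdots c(w_k)\chi\|^2$. We put
\[
\av X_\chi=\langle\chi,X\chi\rangle,\qquad p_j=\sum_iz_i^j,\qquad L=\sum_iz_i\partial_i,\qquad \Delta=\prod_{i<j}(z_i-z_j).
\]
Haldane's Hamiltonian $H$ is the sum, over unordered pairs, of the projections onto relative degree one. Let $\cZ=\bigoplus_n\cZ_n$ be its kernel, and let $P$ project onto $\cZ$. The space $\cZ_n$ is the closure of $\Delta^3$ times the symmetric polynomials.

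\begin{thm-others}[\cite{gap}, planar case]
For every particle number and every total degree, $H$ has no spectrum in $(0,1/25)$.
\end{thm-others}

The eigenvalues $k=0,1,\dots$ of $\cL=L-3n(n-1)/2$ on $\cZ_n$ are called {\em levels}, and $\Pi_k$ projects onto the levels $\le k$. Level $0$ is spanned by the unit vector $\Psi=\Psi_n\propto\Delta^3$, and level $1$ by $p_1\Psi$. The measure \eqref{eq:gibbs} corresponds to the unit vector $\Psi^t\propto\ee^{tp_2/2}\Psi$. An operator $X$ has {\em mode} $j$ if $[L,X]=jX$.

The Newton polytope of a product is the sum of the Newton polytopes. Hence the exponents of any monomial in a vector of level $k$ are majorized by
\begin{equation}\label{eq:root}
\big(0,3,\dots,3(n-2),\,3(n-1)+k\big).
\end{equation}
In particular, only orbitals $l\le R^2+k$ are occupied.

\subsection{Local operators}

Let $\cA_k$ be the $*$-algebra generated by $1,c_0,\dots,c_{k-1}$. Let $\cA$ consist of the operators for which all the seminorms $\|A\|_p=\|A\|+\sup_kk^p\dist(A,\cA_k)$ are finite. These are the operators located near the origin.

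Translations $\tau_w$ and rotations $\rot_\theta$ act by conjugation with $\exp(\bar wp_1-wp_1^*)$ and $\ee^{-i\theta L}$. The derivatives of $\tau_{x+iy}$ at $0$ are denoted by $\partial_x,\partial_y$. For a function $f$ we put
\[
A[f]=\int f(w)\,\tau_wA\,\dd w .
\]
For example $H=2(c_0^*c_1^*c_1c_0)[1]$. With $\varrho_0=c_0^*c_0$, the operator $\varrho_0[f]$ is the second quantization of the Toeplitz operator with symbol $f$.

Let $\cB\subset\cA$ consist of the number-conserving elements that commute with $P$. The next three lemmas are proved in the appendix. The first two adapt the quasi-adiabatic method of \cite{BMNS,hastings}; for Landau levels see also \cite{BDN,stab}.

\begin{lemma}\label{lem:local}
{\rm(a)} Translations and the metaplectic group act smoothly on $\cA$, and the seminorms of $\tau_wA$ grow polynomially in $w$. If $A$ is even, then $[A,\tau_wB]=\cO(\av w^{-\infty})$ in every seminorm.

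{\rm(b)} If $\Phi\in\cA$ conserves number and kills the vacuum, then $\|\Phi[1]\|\le Cn$ on the $n$-particle space. For a smooth family $\Phi_s$ of Hermitian elements of this kind, the dynamics generated by $\Phi_s[1]$ acts continuously on $\cA$.

{\rm(c)} If $F:\RR\to\CC$ and all its derivatives are bounded, then $F(\ad H)$ is continuous on $\cA$.
\end{lemma}

Fix an even real $F\in C_c^\infty(-1/25,1/25)$ with $F(0)=1$. By the gap, $F(\ad H)A$ commutes with $P$ and equals $PAP$ on $\cZ$. We call it the {\em projection} of $A$. Let $\varrho\in\cB$ be the projection of $\varrho_0$.

\begin{lemma}\label{lem:dress}
{\rm(a)} For number-conserving $A,B\in\cA$ we have $PA(1-P)\tau_wB=C_w$ on $\cZ$, where $C_w\in\cB$ is $\cO(\av w^{-\infty})$ in every seminorm.

{\rm(b)} $\varrho=\varrho_0+\sum_{a,b\in\{x,y\}}\partial_a\partial_bA_{ab}$, where the $A_{ab}\in\cA$ are Hermitian, conserve number and kill the vacuum.
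\end{lemma}

For $A\in\cB$ let $\delta_fA=\int f(v)[\tau_v\varrho,A]\,\dd v$, so that $[\varrho[f],\tau_wA]=\tau_w\delta_{f(w+\cdot)}A$. The particle number, $p_1$, $p_1^*$ and $L$ commute with $H$. Therefore
\begin{equation}\label{eq:delta}
\delta_1=0,\qquad 2i\delta_y=\partial_x,\qquad 2i\delta_x=-\partial_y,\qquad
[L,\tau_rA]=\tau_r\big(ir\partial_y+\delta_{|z|^2}\big)A\quad(r\in\RR).
\end{equation}
Put $\{f,g\}=\bar\partial f\,\partial g-\partial f\,\bar\partial g=\frac i2(f_yg_x-f_xg_y)$. The following is a form of the density algebra of \cite{GMP}. From here on, operator identities are meant on $\cZ$.

\begin{lemma}\label{lem:GMP}
{\rm(a)} For smooth $f,g$ with polynomially bounded derivatives,
\[
[\varrho[f],\varrho[g]]=\varrho[\{f,g\}]+\int B\big[(\partial^\alpha f)(\cdot+u)\,(\partial^{\alpha'}g)(\cdot+v)\big]\,\dd\mu(\alpha,\alpha',u,v,B).
\]
Here $|\alpha|=|\alpha'|=2$, $B\in\cB$, and $\mu$ is a fixed measure with $\int\av u^p\av v^p\|B\|_p\,\dd|\mu|<\infty$ for all $p$.

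{\rm(b)} If $q$ is a polynomial in $x,y$ of degree $\le4$, then $\delta_q\varrho=\partial_xB+\partial_yB'$ with $B,B'\in\cB$. If $q$ is even, then $B$ and $B'$ are rapidly convergent integrals of commutators of translates of $\varrho$.
\end{lemma}

\subsection{Asymptotic notation}

We write $X\prec X'$, or $X=\Op(X')$, if $\|X\|\le C_\varepsilon R^\varepsilon X'$ for all $\varepsilon>0$. A quantity is {\em negligible} if it is $\cO(R^{-\infty})$. Negligible terms are often left out.

An $R$-dependent element or subset of $\cB$ is {\em tame} if each seminorm is $\prec1$ on it. By a diagonal argument, tame operators have range $R^{o(1)}$ up to negligible errors. That is, they lie in some $\cA_k$ with $k\prec1$, and their translates commute beyond a distance $\prec1$. Also, if a bound $u_R(A)\prec b_R$ on continuous linear functionals holds for all tame $A$, then
\begin{equation}\label{eq:seminorm}
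|u_R(A)|\le C_\varepsilon R^\varepsilon b_R\|A\|_{p(\varepsilon)}\qquad\text{for all }A\in\cB,
\end{equation}
since normalized counterexamples for $p=1,2,\dots$ would form a tame sequence.

The following lemma extends an argument of Buchholz and Schulz-Mirbach \cite{BS} to families.

\begin{lemma}\label{lem:EB}
Let $X_a$ be operators on $\cZ_n$ with modes $\le-j<0$. Let $M$ be the norm of the operator matrix $(\Pi_k[X_a,X_b^*]\Pi_k)_{a,b}$. Then $\sum_a\|X_a\chi\|^2\le Mk/j$ for all unit vectors $\chi=\Pi_k\chi$.
\end{lemma}

\begin{proof}
Let $b_k$ be the top eigenvalue of $\sum X_a^*X_a$ on the levels $\le k$, with unit eigenvector $\chi$. Then
\begin{equation}\label{eq:square}
\Big\|\sum X_a^*X_a\chi\Big\|^2=\sum_{a,b}\langle X_a\chi,[X_a,X_b^*]X_b\chi\rangle+\sum_{a,b}\langle X_bX_a\chi,X_aX_b\chi\rangle .
\end{equation}
This gives $b_k^2\le(M+b_{k-j})b_k$. Since $b_k=0$ for $k<j$, the claim follows by induction.
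\end{proof}

\section{Commutators in the bulk of the disk}\label{sec:bulk}

Let $\chi\in\cZ_n$ be a unit vector of level $k\prec R^2$. Its expectations are rotation invariant. For $r\ge0$ put $\av A_r=\av{\tau_rA}_\chi$ and $\nu(r)=\av\varrho_r$. Define
\[
m(r)=\sup|\av{[A,B]}_r|,\qquad \widetilde m(r)=\sup\|\tau_r[A,B]\chi\|,
\]
where $A,B$ run over a tame set. This set may be enlarged from line to line, and a bound on $m$ or $\widetilde m$ means a bound for every tame set. For example, if $A$ is tame and $f$ is polynomially bounded, then by \eqref{eq:delta}
\begin{equation}\label{eq:mex}
\av{\delta_fA}_r=\cO(m),\qquad \nu'=\cO(m),\qquad \av{\partial_yA}_r=\cO(m/r).
\end{equation}
By \eqref{eq:root}, $m$ and $\widetilde m$ are $\cO(r^{-\infty})$ for $r\ge2\sqrt{R^2+k}$, so only $r\prec R$ matters. Let
\[
d(r)=\min(r,|r-R|),\qquad h(r)=r(r^2-R^2)/R^2 .
\]
We have $|h|\ge d/2$ everywhere, and $|h|\asymp d$ for $r\le2R$.

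\begin{prop}\label{prop:bulk}
Let $p$ be odd, and assume $p=1$ or $k=0$. Then
$\displaystyle\int_0^\infty h^{2p}\,(m+\widetilde m^2)\,\dd r\prec1+k$.
\end{prop}

We first reduce this to a statement about the density alone. The idea is that an almost constant density forces $\av{\cdot}_r$ to be almost invariant under local rotations. A half-turn exchanges the operators that raise the level with those that lower it, and the latter are small by Lemma \ref{lem:EB}.

\begin{lemma}\label{lem:bulk}
Let $D_p=-\int h^{2p}\nu'\,\dd r$. The integral in Proposition \ref{prop:bulk} is $\prec1+k+\max(D_p,0)$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$, and put $\ell=R^\delta$, $d_0=\ell^{50}$ and $I(F)=\int_{d(r)\ge d_0}h^{2p}F\,\dd r$. The region $d\le2d_0$ contributes $\Op(d_0^{2p+1})$. Suppose that
\begin{equation}\label{eq:hyp}
I(m+\widetilde m^2)\prec Q,\qquad\text{where}\quad Q\ge d_0\big(d_0^{2p+1}+k+\max(D_p,0)\big).
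\end{equation}
We will show that $I(m+\widetilde m^2)\prec Q\ell^{-1/2}$. Since \eqref{eq:hyp} holds with $Q=R^C$, and $\delta$ is arbitrary, finitely many repetitions prove the lemma.

Below, $A$ is tame and Hermitian, and may depend on $r$. We write
\[
\cV(X)=\av{X^*X+XX^*}_\chi=\av{[X^*,X]}_\chi+2\|X^*\chi\|^2,
\]
so that $|\av{[X,X'^*]}_\chi|^2\le\cV(X)\cV(X')$.

{\em Step 1: lowering operators.} The operator $A_{r,j}=r^{1/2}\int_0^{2\pi}\ee^{ij\theta}\rot_\theta\tau_rA\,\dd\theta$ has mode $j$. It is negligible unless $j\prec\av r$. For $\lambda\ge1$ we claim
\begin{equation}\label{eq:lower}
\int_1^\infty\frac{h^{2p}}{r}\sum_{j\ge r/\lambda}\|A_{r,j}^*\chi\|^2\,\dd r\prec\lambda k .
\end{equation}
For $k=0$ the left side vanishes. For $p=1$ we have $h^2\prec r^2$. Apply Lemma \ref{lem:EB} to the $A^*_{r,j}$, with $r$ in a unit-spaced subset of $[r_0,2r_0]$. Up to a constant, their commutator matrix is a compression of the integral operator in $\theta$ with kernel $\sqrt{rr'}\,[\rot_\theta\tau_rA,\rot_{\theta'}\tau_{r'}A]$. Its norm is $\prec1$ by Schur's test. Hence $\sum_{r,j}\|A^*_{r,j}\chi\|^2\prec\lambda k/r_0$. Averaging over the subset and summing over dyadic $r_0$ gives \eqref{eq:lower}.

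{\em Step 2: two variances.} Let $q>0$ and $j=\lceil qr\rceil$. The function $\av{[\tau_rA,\rot_\theta\tau_rA]}_\chi$ is odd in $\theta$. Substituting $y=r\theta$, we get
\begin{equation}\label{eq:AA}
\av{[A_{r,j}^*,A_{r,j}]}_\chi=2\pi\av{C_q(A)}_r+\cO(m/r),\qquad C_q(A)=i\int_\RR\sin(qy)\,[A,\tau_{iy}A]\,\dd y .
\end{equation}
Let $\lambda\in\{\ell,\ell^8\}$, and let $I_\lambda$ be the average of $I$ over $q\in[1/\lambda,2/\lambda]$. Since $\av{C_q(A)}_r=\cO(qm)$, \eqref{eq:lower} and \eqref{eq:AA} give
\begin{equation}\label{eq:VA}
I_\lambda(\cV(A_{r,j}))\prec Q/\lambda .
\end{equation}
Next take a real $\varphi\in C_c^\infty(-1,1)$ that equals the cosine near $0$. Put
\[
g(w)=\ee^{ij\arg w}\varphi\big(q(|w|-r)\big),\qquad G=r^{-1/2}\varrho[g].
\]
The derivatives of $g$ of order $l$ are $\cO(q^l)$. The operator $G$ is an integral of the $\varrho_{r',j}$ over $|r'-r|\le\lambda$ with bounded coefficients. So \eqref{eq:lower} gives $I_\lambda(\|G^*\chi\|^2)\prec\lambda^4k\le Q\ell^{-18}$. By rotation invariance,
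\[
\av{[G^*,G]}_\chi=-\frac2r\int\varphi\big(q(r'-r)\big)\,\av{\delta_{g(r'+\cdot)}\varrho}_{r'}\;r'\,\dd r' .
\]
Expand $g(r'+\cdot)$ in Taylor's series. The first-order term is
\[
-\frac jr\int\varphi\big(q(r'-r)\big)^2\,\nu'(r')\,\dd r' .
\]
Applying $I$ to it gives $D_p\int\varphi^2+\Op(Q\lambda/d_0)$, because $j/(qr)$ and $h(r)/h(r')$ are $1+\cO(\lambda/d_0)$.

In the second-order term we use Lemma \ref{lem:GMP}(b). We integrate the $\partial_x$ part by parts in $r'$, and apply \eqref{eq:mex} to the $\partial_y$ part. This term and the remainder are then both $\cO(q^3\int_{|r'-r|\le\lambda}m\,\dd r')$.

Alternatively, Lemma \ref{lem:GMP}(b) bounds all terms up to order four by means of
\[
m_1(r)=\sup\big(|\av{\partial_xA}_r|+|\av{\partial_yA}_r|\big),
\]
with a remainder $\cO(q^5\int_{|r'-r|\le\lambda}m\,\dd r')$. The two methods give
\begin{equation}\label{eq:VG}
I_\lambda(\cV(G))\prec Q\lambda^{-2},\qquad I_\ell(\cV(G))\prec I(m_1)+Q\ell^{-4}.
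\end{equation}

{\em Step 3: local symmetries.} We have $\av{[G,A_{r,j}^*]}_\chi=2\pi\av{\delta_{g(r+\cdot)}A}_r$. Up to terms of order $q^3+1/r$, the function $g(r+v)$ equals $1+iq\,{\rm Im}\,v-q^2|v|^2/2$. Therefore
\[
\big|q\av{\partial_xA}_r-q^2\av{\delta_{|z|^2}A}_r\big|\le C\sqrt{\cV(G)\cV(A_{r,j})}+\cO(q^3m).
\]
Apply $I_\lambda$, the Cauchy--Schwarz inequality, \eqref{eq:VA} and \eqref{eq:VG}. With $\lambda=\ell^8$, and \eqref{eq:mex} for $\partial_y$, this gives $I(m_1)\prec Q\lambda^{-1/2}=Q\ell^{-4}$. With $\lambda=\ell$ it then gives $I(|\av{\delta_{|z|^2}A}_r|)\prec Q\ell^{-1/2}$. Since $\delta_{|z|^2}$ generates rotations,
\begin{equation}\label{eq:half}
I\big(\sup|\av{B-\rot_\pi B}_r|\big)\prec Q\ell^{-1/2},
\end{equation}
with the supremum over any tame set.

{\em Step 4: conclusion.} Note that $C_q(\rot_\pi A)=-\rot_\pi C_q(A)$. Add \eqref{eq:AA} for $A$ and for $\rot_\pi A$, and use \eqref{eq:half}, \eqref{eq:lower} and $\cV\ge0$. This yields
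\[
I\Big(r^{-1}\sum_{j\ge r/\ell}\cV(A_{r,j})\Big)\prec Q\ell^{-1/2}.
\]
Split $\tau_rA=A'+A''$, where $A'$ is the average of $\rot_\theta\tau_rA$ against the de la Vall\'ee Poussin kernel of order $\lceil r/\ell\rceil$. The last bound implies $I(\|A''\chi\|^2)\prec Q\ell^{-1/2}$. Split $\tau_rB$ in the same way. Then
\[
\tau_r[A,B]=[A'',B'']+[\tau_rA,B']+[A',\tau_rB]-[A',B'] .
\]
The kernel is $\cO(r/\ell)$ and has bounded $L^1$ norm, and only relative angles $\prec1/r$ contribute to a commutator. So each of the last three terms is $\ell^{-1}$ times an average of rotated tame commutators located at $r$. Hence $I(m+\widetilde m^2)\prec Q\ell^{-1/2}+Q\ell^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bulk}]
Let $p=1$. Integration by parts gives $D_1=R^{-4}\av{\varrho[3|z|^4-4R^2|z|^2+R^4]}_\chi$. This is the expectation of the sum, over the occupied orbitals, of the convex function
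\[
R^{-4}\big(3(l+1)(l+2)-4R^2(l+1)+R^4\big).
\]
By \eqref{eq:root} and Karamata's inequality, $D_1\le R^{-4}(6n^2+2R^2k+3k^2)\prec1$.

Now let $\chi=\Psi$ and let $p$ be odd. The function $g=h(|z|)^p\ee^{i\arg z}$ is a polynomial, and $G=\varrho[g]$ has mode one. So $G^*\Psi=0$, and $G\Psi$ is a multiple of $p_1\Psi$, whose squared norm is $n$. Thus
\[
\av{[G^*,G]}_\Psi=\frac1n\big|\av{[p_1^*,G]}_\Psi\big|^2\le C\Big(\int|h|^pm\,\dd r\Big)^2 .
\]
By antisymmetry of the commutator, the left side equals $-2i\int h^p\av{\delta_{{\rm Im}\,g(r+\cdot)}\varrho}_r\,r\,\dd r$. The linear Taylor term of ${\rm Im}\,g(r+\cdot)$ contributes $D_p$. The higher Taylor coefficients are $\cO((1+d)^{p-1}/r)$.

Put $M_p=\int h^{2p}m\,\dd r$, and split the integrals at $d=R^\delta$. The case $p=1$ gives $\int_{d\ge R^\delta}m\,\dd r\prec R^{-2\delta}$. By the Cauchy--Schwarz inequality,
\[
D_p\le C\Big(\int|h|^pm\,\dd r\Big)^2+C\int(1+d)^{2p-1}m\,\dd r\prec R^{(2p+2)\delta}+R^{-\delta}M_p .
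\]
Lemma \ref{lem:bulk} gives $M_p\prec1+\max(D_p,0)$, so the last term can be absorbed. As $\delta$ is arbitrary, $\max(D_p,0)\prec1$.
\end{proof}

\section{From the ellipse to the disk}\label{sec:ellipse}

Let $S_+=\frac12\sum z_i^2$ and $S_-=\frac12\sum\partial_i^2$. The metaplectic group $\exp s(S_+-S_-)$ implements the area-preserving maps
\[
g_s(w)=w\cosh s+\bar w\sinh s .
\]
When $\tanh s=t$, the map $g_s$ takes the disk of radius $R$ onto $K$. This group does not preserve $\cZ$, so we project its generator and set
\[
S=\varrho[i\,{\rm Im}\,z^2],\qquad U_s=\ee^{sS},\qquad \alpha_sA=U_s^{-1}AU_s .
\]
By Lemma \ref{lem:dress}(b), $S=S_+-S_-+i\Phi[1]$ with $\Phi\in\cA$ Hermitian. So $U_s$ is the metaplectic flow composed with a flow as in Lemma \ref{lem:local}(b). It is unitary, preserves the smooth vectors of $L$, and commutes with $P$. The automorphisms $\alpha_s$ act smoothly on $\cB$, and $\alpha_s\tau_{g_s(w)}=\tau_w\alpha_s$.

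We call a vector {\em low} if it is negligibly close to the range of $\Pi_k$ for some $k\prec1$.

\begin{prop}\label{prop:low}
If $\tanh s=t$, then $\chi^t:=U_s^{-1}\Psi^t$ is low.
\end{prop}

\subsection{An exact equation}

The Calogero operator $\widehat S_-=S_--6\sum_{i<j}(z_i-z_j)^{-2}$ satisfies
\[
\Delta^{-3}\widehat S_-\Delta^3=\frac12\sum_i\partial_i^2+3\sum_{i<j}\frac{\partial_i-\partial_j}{z_i-z_j}.
\]
So it preserves $\cZ_n$ and kills $\Psi$. We have $[\widehat S_-,S_+]=L+n/2$, and $S_+,\widehat S_-$ have modes $\pm2$. Put
\[
\cC_s=\cosh(2s)\Big(L+\frac n2\Big)-\sinh(2s)\big(S_++\widehat S_-\big)-\frac{3n(n-1)+n}2 .
\]
Conjugation by $\ee^{-tS_+}$ takes $L$ to $L+2tS_+$, and $\widehat S_-$ to $\widehat S_-+t(L+n/2)+t^2S_+$. From this and the commutation relations we obtain
\begin{equation}\label{eq:calogero}
\cC_s\Psi^{\tanh s}=0,\qquad \cC_0=\cL,\qquad \partial_s\cC_s=[S_+-\widehat S_-,\cC_s].
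\end{equation}
On $\cZ_n$ we have $S_+-\widehat S_-=S+Y$, where
\[
Y=6P\sum_{i<j}\frac1{(z_i-z_j)^2}=3\iint\frac{P\,c(w)^*c(w')^*c(w')c(w)}{(w-w')^2}\,\dd w\,\dd w' .
\]
Let $\phi(v)$ be a smooth function equal to $3v^{-2}$ for $|v|\ge1$. Since $c(v)c(0)=\cO(|v|)$, the kernel $3v^{-2}-\phi(v)$ contributes an operator $\Phi[1]$ with $\Phi\in\cB$. Splitting at $|v|=R$ shows that $\varrho_0[\phi(w-\cdot)]$ has norm $\cO(\log R)$ on $n-1$ particles. Hence $\|Y\|=\cO(R^2\log R)$. By Lemma \ref{lem:dress}(a),
\begin{equation}\label{eq:Y}
Y_s:=U_s^{-1}YU_s=\iint\phi\big(g_s(w-w')\big)\,\tau_w(\alpha_s\varrho)\,\tau_{w'}(\alpha_s\varrho)\,\dd w\,\dd w'+\Phi'_s[1].
\end{equation}
Here and below, $\Phi'_s$, $\Phi''_s$ and $B_s$ are elements of $\cB$ that kill the vacuum, do not depend on $n$, and are smooth in $s$.

The operator $M_s=\cC_s-\sinh(2s)Y$ equals $\varrho[q_s]$ plus a constant independent of $s$, where
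\[
q_s=\cosh(2s)\big(|z|^2-\tfrac12\big)-\sinh(2s)\,{\rm Re}\,z^2 .
\]
The function $\partial_sq_s-\{i\,{\rm Im}\,z^2,q_s\}$ is constant. So Lemma \ref{lem:GMP}(a) gives $\partial_sM_s-[S,M_s]=B_s[1]$, and integration yields
\begin{equation}\label{eq:E}
U_s^{-1}\cC_sU_s=\cL+E_s,\qquad E_s=\sinh(2s)Y_s+\Phi_s''[1].
\end{equation}
In these terms \eqref{eq:calogero} reads
\begin{equation}\label{eq:lax}
\cL\chi^t=-E_s\chi^t\quad(\tanh s=t),\qquad E_s=\int_0^s\big([Y_u,\cL]+[Y_u,E_u]\big)\,\dd u .
\end{equation}
The norm bound $\|E_s\|=\cO(R^2\log R)$ is far too weak for Proposition \ref{prop:low}. But by \eqref{eq:lax} the mode zero of $E_s$ consists of commutators. We now show that such commutators are small compared with $\cL$.

\subsection{Commutators of extensive operators}

Fix a small $\delta>0$ and let $J=\lceil R^\delta\rceil$. A {\em word} is a product $\tau_{w_1}A_1\cdots\tau_{w_p}A_p$ of a bounded number of {\em letters}, with $A_i$ tame and $|w_i|\prec R$. To a word we attach
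\[
\sigma_1=\sum_i\av{w_i}^{-1},\qquad \sigma_2=\max_{i,j}|\ee^{i\arg w_i}-\ee^{i\arg w_j}| .
\]
An integral of words against a measure $\mu$ is {\em short} if, uniformly in $z$,
\begin{equation}\label{eq:short}
\int_z\sigma_1\,\dd|\mu|\prec\av z^{-1},\qquad \int_z\sigma_2\,\dd|\mu|\prec J\av z^{-1}.
\end{equation}
Here $\int_z$ runs over the words with a letter within distance one of $z$. The first condition implies $\int_z\dd|\mu|\prec1$, so the operator has norm $\prec R^2$.

Let $\fX$ consist of the sums of a short operator and an operator $\iint\psi(w,w')\tau_w\varrho\,\tau_{w'}\varrho\,\dd w\,\dd w'$, where $\psi$ is supported in $|w|,|w'|\prec R$ and
\[
|\psi|\prec\av{w-w'}^{-2},\qquad
|\nabla\psi|+|\nabla^2\psi|\prec\psi_*:=\av{w-w'}^{-2}\min\Big(1,\frac1{\av{w-w'}}+\frac J{\av w}+\frac J{\av{w'}}\Big).
\]
We have $\int_{|w'|\prec R}\av{w-w'}^{-2}\sigma_1\,\dd w'\prec\av w^{-1}$ and $\sigma_2\le C\av{w-w'}/\av w$. So the density $|\psi|$ satisfies the first condition in \eqref{eq:short}, and the density $\psi_*$ satisfies both. The class $\fX$ is closed under adjoints and under taking modes.

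\begin{lemma}\label{lem:closed}
The commutator of two elements of $\fX$ is short, up to a negligible error.
\end{lemma}

\begin{proof}
By Leibniz's rule, the commutator of two words is a sum of words in which two letters at distance $\prec1$ have merged into their commutator. We call the merged letter the {\em contact}. If the two words carry $\sigma_i$ and $\sigma_i'$, the new word carries at most $\sigma_1+\sigma_1'$ and $\Op(\sigma_1+\sigma_2+\sigma_2')$.

Suppose that both operators are short, and that the letter near $z$ comes from the first word. Integrate over the second word first. The functions $1$, $\sigma_1'$, $\sigma_2'$ then give $\Op(1)$, $\Op(\sigma_1)$, $\Op(J\sigma_1)$. Integrating over the first word gives \eqref{eq:short}.

Suppose that a letter $\tau_w\varrho$ of a $\psi$-term meets a letter at $v$ of a short operator. Since $\delta_1=0$, we may replace $\psi(w,w')$ by $\psi(w,w')-\psi(v,w')=\Op(\psi_*)$. If two $\psi$-terms meet, Lemma \ref{lem:GMP}(a) puts at least one derivative on each kernel. In both cases the previous count applies.
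\end{proof}

The next proof draws a bound from the positivity of conjugates of $\cL$. This device is familiar in the theory of positive energy representations \cite{JN}.

\begin{lemma}\label{lem:comm}
Let $X,X'\in\fX$ have modes $j$ and $-j$, with $j=\cO(J)$. If $J^5\le k\prec R^2$, then $[X',X]\Pi_k\prec k/\sqrt J$.
\end{lemma}

\begin{proof}
Suppose that $[X',X]\Pi_k\prec Q$ for all such pairs. This holds with $Q=R^2$. It suffices to improve $Q$ to $k/\sqrt J+QJ^{-1/4}$. By polarization we only need to bound $\av{[X^*,X]}_\chi$, where $\chi$ is a unit vector of some level $\le k$.

By averaging over rotations, we may assume that the measure representing $X$ is rotation covariant. Let $e(w)=\ee^{i(\pm J-j)\arg w}\,\vartheta(|w|/J)$, where $\vartheta$ is smooth, vanishes near $0$, and equals $1$ on $[1,\infty)$. Multiply each word of $X$ by the value of $e$ at its first letter. This gives operators $X_\pm\in\fX$ of modes $\pm J$. We claim that
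\begin{equation}\label{eq:modul}
\av{[X_\pm^*,X_\pm]-[X^*,X]}_\chi\prec J^2\sqrt k\le k/\sqrt J .
\end{equation}
Consider a pair of words with marked letters at $u,u'$, whose contact is formed by letters at $v,v'$. It enters the difference with the factor
\[
\bar e(u)e(u')-1=\big(\bar e(u)-\bar e(v')\big)e(u')+\bar e(v')\big(e(u')-e(v')\big)+\big(|e(v')|^2-1\big).
\]
The three terms are $\Op(J(\sigma_1+\sigma_2))$, $\Op(J(\sigma_1'+\sigma_2'))$ and $\cO(J/\av{v'})$.

If the first word comes from a $\psi$-term, we use $\delta_1=0$ in the variable $v$ when treating the first term. If the second word does, we use $\delta_1=0$ in the variable $v'$ when treating the second term. The coefficient concerned is then replaced by its increment between $v$ and $v'$. For the first word this increment is $\Op(J(\sigma_1+\sigma_2)\psi_*+J\av v^{-1}\av{w-w'}^{-2})$, where $w,w'$ are its two positions, and likewise for the second.

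In all cases the words with contact near $z$ have total weight $\prec J^2/\av z$. Commute the contact to the right end of its word. This produces only further commutators at $z$, so each word has expectation $\prec\widetilde m(|z|)$. The left side of \eqref{eq:modul} is therefore $\prec J^2\int\widetilde m\,\dd r$. By Proposition \ref{prop:bulk} with $p=1$ and the Cauchy--Schwarz inequality, $\int\widetilde m\,\dd r\prec\sqrt k$. This proves \eqref{eq:modul}.

Now put $Z=X_\pm-X_\pm^*$ and $\eta=J^{-1/4}$. We have $[\cL,Z]=\pm J(X_\pm+X_\pm^*)$, which has expectation zero in $\chi$. Taylor's formula gives
\[
0\le\av{\ee^{-\eta Z}\cL\,\ee^{\eta Z}}_\chi\le k\pm\eta^2J\av{[X_\pm^*,X_\pm]}_\chi+\Op(\eta^3JQ).
\]
Indeed, by Lemma \ref{lem:closed}, the part of mode zero in each term of order $\ge3$ is $J$ times a sum of commutators of the kind that we assumed to be $\prec Q$. The remainder of order $l$ has norm $\prec\eta^lJR^2$, because $\ee^{\eta Z}$ is unitary, and $l$ is arbitrary. Using both signs and \eqref{eq:modul}, we get $\av{[X^*,X]}_\chi\prec k/\sqrt J+\eta Q$.
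\end{proof}

\subsection{Proof of Proposition \ref{prop:low}}

Let $k_1=R^2\log^2R$. Insert a smooth radial cutoff at radius $R\log^2R$ into each spatial integral in \eqref{eq:Y} and \eqref{eq:E}. By \eqref{eq:root}, this changes $Y_s$, $E_s$ and their adjoints negligibly on the levels $\le3k_1$.

By Lemma \ref{lem:GMP}(b), $\alpha_s\varrho-\varrho=-i\int_0^s\alpha_u\delta_{{\rm Im}\,z^2}\varrho\,\dd u$ has the form $\partial_xB+\partial_yB'$. Integration by parts then shows that the cut-off operators belong to $\fX$. Their iterated commutators with $L$ have norm $\prec R^2$, so only the modes $|j|\prec1$ matter.

Let $J^5\le k\le2k_1$. By \eqref{eq:lax} and Lemma \ref{lem:comm}, the mode zero of $E_s$ is $\prec k/\sqrt J$ on the levels $\le k$. By Lemma \ref{lem:comm} and Lemma \ref{lem:EB}, applied to a single operator or to its adjoint, each other mode is $\prec kJ^{-1/4}$. Thus
\[
E_s\Pi_k\prec kJ^{-1/4}.
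\]
It follows that $\cL^{-1}(1-\Pi_{J^5})E_s$ has norm $o(1)$. Its part with range above level $k_1$ is $\cO(1/\log R)$. If the levels are grouped in blocks of length $J$, the remaining part is block tridiagonal up to a negligible error, with entries $\prec J^{-1/4}$.

For $J^5\le k\le2J^5$, the first equation in \eqref{eq:lax} now gives
\[
\|(1-\Pi_{k+J})\chi^t\|\le\tfrac12\|(1-\Pi_k)\chi^t\|+\cO(R^{-\infty}).
\]
By iteration, $(1-\Pi_{2J^5})\chi^t$ is negligible. Since $\delta$ is arbitrary, $\chi^t$ is low. \qed

\section{Density in the bulk and the Cauchy transform}\label{sec:cauchy}

\subsection{The low levels}

In this section and the next, $\Pi=\Pi_k$ with an arbitrary $1\le k\prec1$. We call $f$ {\em slowly varying} if it is supported in $|z|\le2R$ and $\nabla^lf\prec R^{-l}$ for all $l\ge0$. For such functions Lemma \ref{lem:GMP}(a) gives
\begin{equation}\label{eq:slow}
[\varrho[f],\varrho[g]]=\varrho[\{f,g\}]+\Op(R^{-2})=\Op(1).
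\end{equation}

\begin{lemma}\label{lem:rigid}
If $f$ is slowly varying, then $\Pi\varrho[f]\Pi=\big(\frac13\int_{|w|<R}f\,\dd w\big)\Pi+\Op(1)$.
\end{lemma}

\begin{proof}
Only $\Op(1)$ modes matter. The nonzero modes are $\prec1$ by \eqref{eq:slow} and Lemma \ref{lem:EB}. So let $f$ be radial, and let $f_0(r)$ be its mean over the disk of radius $r$. For a unit vector $\chi$ of level $k'\le k$ we have $\av{\varrho[f]}_\chi=-\int r^2f_0\,\nu'\,\dd r$. Write
\[
r^2f_0(r)=f_0(R)\,r^2+c\,r^2(r^2-R^2)R^{-2}+\Op(h^2),\qquad c\prec1 .
\]
The first term contributes $nf_0(R)$, which is the claimed constant. The second contributes $c(2k'-n)R^{-2}\prec1$. The third contributes $\Op(1)$ by Proposition \ref{prop:bulk}.
\end{proof}

For $1\le j\le k$ let $a_j$ be the adjoint in $\cZ_n$ of $a_j^*=R^{-j}p_j$. The $a_j$ commute. On low levels, $a_j^*$ differs negligibly from $\varrho[f_j]$, where $f_j$ is $(z/R)^j$ cut off between the radii $R+R/2k$ and $R+R/k$. This function is slowly varying. So \eqref{eq:slow} and Lemma \ref{lem:rigid} give
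\begin{equation}\label{eq:CCR}
\Pi[a_i,a_j^*]\Pi=\frac j3\,\delta_{ij}\Pi+\Op(R^{-2}).
\end{equation}

\begin{lemma}\label{lem:schur}
Let $X$ be an operator on $\cZ_n$. If $\Pi[a_j,X]\Pi$ and $\Pi[a_j^*,X]\Pi$ have norm $\le\eta$ for all $j\le k$, then $\Pi(X-\av X_\Psi)\Pi\prec\eta$.
\end{lemma}

\begin{proof}
Let $Q=\sum_ja_j^*a_j$. In \eqref{eq:square} the last sum is now nonnegative, so \eqref{eq:CCR} gives $Q^2\ge Q/4$ on the levels $\le k$. The power sums generate the symmetric polynomials, so $Q$ has no kernel on the levels $1,\dots,k$. Hence $Q\ge1/4$ there.

By taking modes and adjoints, and subtracting $\av X_\Psi$, we may assume that $X$ has a mode $\le0$ and that $X\Psi=0$. Let $\mu_l=\|X\Pi_l\|$. If $\mu_l>\mu_{l-1}$, take a unit vector $\chi$ of level $l$ with $X^*X\chi=\mu_l^2\chi$. Then
\[
\mu_l^2\av Q_\chi=\sum_j\|Xa_j\chi\|^2+\sum_j\langle a_j\chi,[a_j,X^*X]\chi\rangle\le\mu_{l-1}^2\av Q_\chi+2\eta\mu_l\sqrt{k\av Q_\chi}.
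\]
So $\mu_l-\mu_{l-1}\le4\sqrt k\,\eta$. As $\mu_0=0$, we get $\mu_k\prec\eta$.
\end{proof}

\begin{prop}\label{prop:flat}
Let $\varepsilon>0$, and let $A,B$ be tame. Uniformly over $w\in K$ with $\dist(w,\partial K)\ge R^\varepsilon$,
\[
\av{\tau_wA}_{\Psi^t}=\av A_\Psi+\cO(R^{-\infty}),\qquad \av{[A,B]}_\Psi=\cO(R^{-\infty}).
\]
\end{prop}

\begin{proof}
First take points $w$ with $|w|\le R-R^\varepsilon$. Suppose that $\Pi\tau_w[A,B]\Pi\prec\eta$ for all tame $A,B$ and all $\Pi$. The commutators of $\varrho[f_j]$ and $\varrho[\bar f_j]$ with $\tau_wA$ are $R^{-1}$ times averages of such commutators. By Lemma \ref{lem:schur},
\begin{equation}\label{eq:scalar}
\Pi\big(\tau_wA-\av{\tau_wA}_\Psi\big)\Pi\prec\eta/R .
\end{equation}
Along a subsequence, either $|w|\ge R^{\varepsilon'}$ for some $\varepsilon'>0$, or $|w|\prec1$. In the first case $\av{\tau_w[A,B]}_\Psi$ is negligible by Proposition \ref{prop:bulk} with $p$ large. In the second case $\tau_wA$, $\tau_wB$ and their adjoints map $\Psi$ to low vectors, so \eqref{eq:scalar} gives $\av{\tau_w[A,B]}_\Psi\prec\eta/R$. In both cases, \eqref{eq:scalar} applied to $[A,B]$ improves $\eta$ to $\eta/R$. By iteration $\eta$ is negligible.

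The gradient of $\av{\tau_wA}_\Psi$ in $w$ and the derivative of $\av{\alpha_sA}_\Psi$ in $s$ are expectations of commutators, so they are negligible too. Since $\chi^t$ is low, we have, up to negligible errors,
\[
\av{\tau_{g_s(w)}A}_{\Psi^t}=\av{\tau_w\alpha_sA}_{\chi^t}=\av{\alpha_sA}_\Psi=\av A_\Psi .\qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{thm2} and \ref{thm3}}

From now on $\nu(w)$ and $\nu_2(w,z)$ are the one- and two-point functions of $\Psi^t$, so that $\rho_n$ corresponds to $3\nu/\pi$. We have $\nu_2(w,z)\le\nu(z)\le1$. By Proposition \ref{prop:low} and \eqref{eq:root}, $\nu$ is negligible on $\{\dist(\cdot,K)\ge R^\varepsilon\}$, both pointwise and in $L^1$.

Since $\varrho$ is rotation invariant, $\varrho\Psi=\nu_0\Psi$ for a number $\nu_0$. Let $w$ be as in Proposition \ref{prop:flat}. Applying that proposition to $(\varrho-\nu_0)^2$ shows that $(\tau_w\varrho-\nu_0)\Psi^t$ is negligible. Thus $\nu(w)=\nu_0+\cO(R^{-\infty})$, and counting particles gives $\nu_0\to1/3$.

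Differentiating the Gibbs density gives Ward's identity
\[
\partial\nu(w)=-(\bar w-tw)\nu(w)+3\int\frac{\nu_2(w,z)}{w-z}\,\dd z .
\]
The left side is negligible, being the expectation of a commutator. By Lemma \ref{lem:dress}(a), $\nu_2(w,z)-\nu_0\nu(z)$ is negligible outside a disk of radius $\prec1$ about $w$. Inside that disk it is, up to a negligible error, a function of $|z-w|$, by Proposition \ref{prop:flat}. So this difference does not contribute, and
\begin{equation}\label{eq:field}
3\int\frac{\nu(z)}{w-z}\,\dd z=\bar w-tw+\cO(R^{-\infty}).
\end{equation}
Testing \eqref{eq:field} against $\bar\partial$ of a bump function gives $3\nu_0=1+\cO(R^{-\infty})$. This proves Theorem \ref{thm2}. Theorem \ref{thm3} follows from \eqref{eq:field} and the classical formula $\int_K(w-z)^{-1}\dd z=\bar w-tw$ for $w\in K$. \qed

\section{Correlations near the boundary}\label{sec:edge}

Let $\omega_n(A)=\av{\tau_RA}_{\Psi_n}$ be the circular state seen from its edge, and let $\fb=i\delta_{y^3}$. The derivation $\fb$ bends the line $x=0$ into a parabola.

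We first compute modulo small shifts in the normal direction. For linear functionals $u,u'$ on $\cB$ we write $u\equiv_lu'$ if there is a number $\sigma\prec R^{1-l}$ such that
\[
u(A)-u'(A)=\sigma\,\omega_n(\partial_xA)+\Op(R^{-l})\qquad\text{for all tame }A .
\]
By \eqref{eq:delta}, $\omega_n(\partial_yA)\prec1/R$.

\subsection{Deformations of the boundary}

By Lemma \ref{lem:schur}, $\Pi\tau_RA\Pi=\omega_n(A)\Pi+\Op(1/R)$ for tame $A$. Apply this to the derivatives of $A$. Taylor's formula then shows that, on low levels, $[a_j^*,\tau_RA]$ and $-[a_j,\tau_RA]$ both equal $\frac j{2R}\omega_n(\partial_xA)+\Op(R^{-2})$. By \eqref{eq:CCR} and a second use of Lemma \ref{lem:schur},
\begin{equation}\label{eq:symbol}
\Pi\,\tau_RA\,\Pi=\Pi\Big(\omega_n(A)-\omega_n(\partial_xA)\,\frac3{2R}\sum_{j\le k}(a_j+a_j^*)\Big)\Pi+\Op(R^{-2}).
\end{equation}
In particular $\av{\tau_R\,\cdot\,}_\chi\equiv_2\omega_n$ for every low unit vector $\chi$.

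\begin{lemma}\label{lem:tangent}
Let $q=x(ax+by)$ with bounded $a,b\in\CC$, and let $q'$ be a fixed quadratic form. Then
\[
\omega_n\delta_{xq'}\equiv_10,\qquad \omega_n\delta_q\equiv_2\frac{ib}{2R}\,\omega_n\fb,\qquad \omega_n\fb\,\delta_q\equiv_1\frac{3ib}2\,\omega_n\fb .
\]
\end{lemma}

\begin{proof}
Let $f$ be slowly varying. Consider the operators $X=R^2\varrho[f]$, with $f=0$ on $|z|=R$, and the operators $X=\Phi[f]$, with $\Phi\in\cB$ fixed.

Both have commutators $\prec1$ with $a_j$ and $a_j^*$ on low levels. For the first this follows from \eqref{eq:slow} and Lemma \ref{lem:rigid}, because $\{f_j,f\}$ and $\{\bar f_j,f\}$ have integral zero over the disk by Stokes' theorem. For the second, Taylor's formula and an integration by parts give $[\varrho[f_j],\Phi[f]]=\Phi[\{f_j,f\}]+\Op(1)=\Op(1)$, and likewise for $\bar f_j$.

So $\Pi(X-\av X_\Psi)\Pi\prec1$ by Lemma \ref{lem:schur}. Since $X\Psi$ and $X^*\Psi$ are low, \eqref{eq:symbol} gives
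\begin{equation}\label{eq:Xequiv}
\av{[X,\tau_R\,\cdot\,]}_\Psi\equiv_20 .
\end{equation}
Use the coordinate $v=x+iy=z-R$, in which the circle is $x+|v|^2/2R=0$. The polynomials below are cut off near $|z|=2R$. The choice $R^2f=(x+|v|^2/2R)\,q'/R$ gives the first claim. The choice $R^2f=(x+|v|^2/2R)(ax+by)$, together with the first claim, gives $\omega_n\delta_q+\frac b{2R}\omega_n\delta_{y^3}\equiv_20$. This is the second claim.

By Lemma \ref{lem:GMP}(a), $[\delta_{y^3},\delta_q]$ equals $\frac{3i}2\delta_{by^3+2axy^2}$ plus commutators with operators $\Phi[1]$, $\Phi'[x]$ and $\Phi''[y]$. By \eqref{eq:Xequiv} these last terms are $\equiv_10$ under $\omega_n$. Since $\omega_n(\delta_q\fb A)\prec1/R$, the third claim follows.
\end{proof}

\begin{prop}\label{prop:frame}
Let $z_0\in\partial K$ have normal ${\bf n}=\ee^{i\varphi}$ and curvature $\kappa$. Uniformly in $z_0$,
\[
\av{\tau_{z_0}\rot_\varphi\,\cdot\,}_{\Psi^t}\equiv_2\omega_n+\frac13\Big(\kappa-\frac1R\Big)\omega_n\fb .
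\]
\end{prop}

\begin{proof}
For $0\le u\le s$, let $R\ee^{i\theta(u)}$ be the point of the circle whose image under $g_u$ has normal $\ee^{i\varphi}$. Put $\gamma_u=\rot_{-\theta(u)}\alpha_u\rot_\varphi$. Then $\gamma_0$ is the identity, and
\begin{equation}\label{eq:frame}
\av{\tau_{z_0}\rot_\varphi A}_{\Psi^t}=\av{\rot_{\theta(s)}\tau_R\gamma_sA}_{\chi^t}.
\end{equation}
The linear map underlying $\gamma_u$ preserves the $y$-axis, so $\gamma_u\tau_{iy}=\tau_{i\lambda(u)y}\gamma_u$ with $\lambda(u)>0$. Since $g_s$ preserves area, $\kappa=\lambda(s)^3/R$.

We have $\partial_u\gamma_u=i\delta_q\gamma_u$ with a real quadratic form $q$ that depends on $u$. Because the $y$-axis is preserved, $q=x(ax+by)$. From $[i\delta_q,\partial_y]=-\frac b2\partial_y$ we get $b=-2\lambda'/\lambda$.

Lemma \ref{lem:tangent} first gives $\omega_n\gamma_u=\omega_n+\Op(1/R)$. Hence $\omega_n\partial_x\gamma_u$ is a bounded multiple of $\omega_n\partial_x$ up to $\Op(1/R)$, and the relations $\equiv_l$ may be composed with $\gamma_u$. The lemma then gives
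\[
\partial_u(\omega_n\fb\gamma_u)\equiv_1\frac{3\lambda'}{\lambda}\,\omega_n\fb\gamma_u,\qquad
\partial_u(\omega_n\gamma_u)\equiv_2\frac{\lambda'}{\lambda R}\,\omega_n\fb\gamma_u .
\]
Integrating, $\omega_n\fb\gamma_u\equiv_1\lambda^3\omega_n\fb$ and $\omega_n\gamma_u\equiv_2\omega_n+\frac{\lambda^3-1}{3R}\omega_n\fb$. Since $\chi^t$ is low, \eqref{eq:frame} and \eqref{eq:symbol} finish the proof.
\end{proof}

\subsection{Adding a particle}

\begin{prop}\label{prop:limit}
The limit $\omega=\lim_n\omega_n$ exists on $\cB$, and $\omega_n\equiv_2\omega+\frac1{3R}\,\omega\fb$.
\end{prop}

\begin{proof}
Let $\Theta$ be multiplication by $\prod_{i\le n}z_i^3$. Then $\xi:=c_0\Psi_{n+1}=b_n\Theta\Psi_n$ for a number $b_n$. Put $\eta=\Theta(\Theta^*\Theta)^{-1}\Psi_n$, so that $\Theta^*\eta=\Psi_n$. Let $R'^2=R^2+3$.

{\em Step 1: $\|\eta\|\le R^C|b_n|$.} The operator $\Theta^*\Theta$ multiplies a Slater determinant by the product of $(l+1)(l+2)(l+3)$ over its orbitals. The logarithm of this factor is concave in $l$. So \eqref{eq:root} gives $\|\eta\|^2\le1/(3n)!$.

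Let $\nu$ be the one-point function of $\Psi_{n+1}$. We have $\|\xi\|^2=\nu(0)\to1/3$. Since $\Psi_{n+1}$ is an eigenvector of $\varrho$, Lemma \ref{lem:dress}(a) shows that $\xi/\|\xi\|$ has one-point function $\nu(w)+\cO(\av w^{-\infty})$, uniformly in $n$. In that state, $\prod|z_i|^{-6}$ has mean $|b_n|^2/\|\xi\|^2$. By Jensen's inequality,
\[
-\log|b_n|^2\le3\int\log|w|^2\,\nu(w)\,\dd w+C .
\]
The function $\nu-\frac13{\bf 1}_{|w|<R'}$ has integral $0$. Its integral against $|w|^2$ is $-R'^2/6$, by the value of $L$. By Theorem \ref{thm2} it is concentrated within distance $\prec1$ of the circle. Expanding $\log|w|^2$ in $|w|^2$ about $R'^2$, we find
\[
3\int\log|w|^2\,\nu\,\dd w=R'^2\log R'^2-R'^2+\cO(1)=\log(3n)!+\cO(\log R).
\]
This proves the bound.

{\em Step 2: a recursion.} Let $A$ be tame. Approximate $\tau_RA$ negligibly by a number-conserving $B\in\tau_R\cA_k$ with $k\prec1$. The algebra $\tau_R\cA_k$ is built on the space $V_k$ spanned by $(z-R)^l\ee^{Rz}$, $l<k$. Multiplication by $z^3$ maps $V_k$ into $V_{k+3}$, and its adjoint $\partial^3$ is invertible on $V_k$.

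Writing $B$ in normal order, we therefore get $\Theta B=B'\Theta$. Here $B'$ is the conjugate of $B$ by the second quantization of the compression of $(z/R)^3$ to $V_{k+M}$, for any fixed $M\ge3$. The logarithm of this compression has trace norm $\prec1/R$. Holomorphic multipliers preserve $\cZ$, so on $\cZ$
\[
B'=\tau_R\,\ee^{\delta_f}A+\Op(R^{-M}),\qquad f(v)=3\log(1+v/R).
\]
Here and below, $f$ and the exponentials stand for their truncated expansions in powers of $1/R$.

We have $\langle\eta,B'\xi\rangle=b_n\av B_{\Psi_n}$. On the other hand, $[B',c_0]$ is negligible, and $\langle\eta,c_0\,\cdot\,\rangle$ vanishes on the positive levels of $\cZ_{n+1}$. So
\[
\langle\eta,B'\xi\rangle=b_n\av{B'}_{\Psi_{n+1}}+\Op(R^{-M}\|\eta\|).
\]
By Step 1 with $M$ large, $\omega_{n+1}=\omega_n\,\ee^{-\delta_f}\,\ee^{(R'-R)\partial_x}+\Op(R^{-4})$.

{\em Step 3: expansion.} Rotation invariance gives $\omega_n\delta_{|R+v|^2}=0$. So we may write the recursion as $\omega_{n+1}=\omega_n\ee^{\delta_{q_1}}\ee^{\delta_{q_2}}\ee^{\delta_{q_3}}+\Op(R^{-4})$, with
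\[
q_1=\frac{3x}R+\frac{3|v|^2}{2R^2},\qquad q_2=-\frac{3v}R+\frac{3v^2}{2R^2}-\frac{v^3}{R^3},\qquad q_3=\Big(\frac{3i}R+\cO(R^{-3})\Big)y .
\]
The terms of order $1/R$ cancel. Derivations with linear symbols commute, and the commutator of a linear one with a quadratic one is linear. By the Campbell--Hausdorff formula and Lemma \ref{lem:tangent},
\[
\omega_{n+1}-\omega_n\equiv_4\frac3{R^2}\,\omega_n\delta_{xv}-\frac1{R^3}\,\omega_n\delta_{v^3}\equiv_4\Big(-\frac32+1\Big)\frac{\omega_n\fb}{R^3}.
\]
The increments are $\prec n^{-3/2}$. So the limit exists, and $\omega_n-\omega\prec1/R$ on tame elements. We may therefore replace $\omega_n$ by $\omega$ on the right side, including in the shift terms. Since $\sum_{l\ge n}(3l)^{-3/2}=\frac2{3R}+\cO(R^{-3})$, summation proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

By Propositions \ref{prop:frame} and \ref{prop:limit}, there is $\sigma(z_0)\prec1/R$ such that, for all tame $A$,
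\begin{equation}\label{eq:almost}
\av{\tau_{z_0}\rot_\varphi A}_{\Psi^t}=\omega(A)+\frac\kappa3\,\omega(\fb A)+\sigma(z_0)\,\omega(\partial_xA)+\Op(R^{-2}).
\end{equation}
It remains to find $\sigma$. For this we use Theorem \ref{thm3}.

For real $\xi$ put $\mu_0(\xi)=\omega(\tau_\xi\varrho)-\frac13{\bf 1}_{\xi<0}$ and $\mu_1(\xi)=\frac13\omega(\fb\tau_\xi\varrho)$. These functions and $\omega(\partial_x\tau_\xi\varrho)$ decay faster than any power. To see this, choose $n$ with $R\asymp|\xi|^M$. By \eqref{eq:seminorm}, replacing $\omega$ by $\omega_n$ costs $\cO(R^{-1/2}|\xi|^C)$, with $C$ independent of $M$. For $\omega_n$ the three quantities are negligible by Proposition \ref{prop:flat}, Theorem \ref{thm2} and \eqref{eq:root}.

Parametrize the boundary by $z_0=g_s(R\ee^{i\theta})=c\,(\ee^{i\theta}+t\ee^{-i\theta})$, where $c=R\cosh s$. Let
\[
e(\theta)=\int\big(\nu-\tfrac13{\bf 1}_K\big)(z_0+\xi{\bf n})\,(1+\kappa\xi)\,\dd\xi
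\]
be the excess charge of the boundary layer. The integral runs over an interval of length $\prec1$, outside which the integrand is negligible. By \eqref{eq:almost},
\begin{equation}\label{eq:charge}
e(\theta)=\int\mu_0\,\dd\xi+\kappa\,e_1-\frac{\sigma(z_0)}3+\Op(R^{-2}),\qquad e_1=\int(\mu_1+\xi\mu_0)\,\dd\xi .
\end{equation}
In the same way, the first moment of the layer is constant up to $\Op(1/R)$.

Let $w=c\,(u+t/u)$ with $|u|=1-R^{-\varepsilon}$. This point lies in $K$, at a distance of order $R^{1-\varepsilon}$ from $\partial K$. Expand the Cauchy kernel in Theorem \ref{thm3} in powers of $\xi$. A constant first moment contributes nothing, since $\oint(w-z_0)^{-2}\dd z_0=0$. Hence
\[
\oint\frac{e\,|\dd z_0|}{w-z_0}\prec R^{-2+3\varepsilon}.
\]
Write $e\,|\dd z_0|=c\,\widetilde e(\theta)\,\dd\theta$ and use
\[
\frac{c\,(u-t/u)}{w-z_0}=-\sum_{j\ge1}\big(u^j-t^ju^{-j}\big)\ee^{-ij\theta}.
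\]
It follows that the Fourier coefficients of the real function $\widetilde e$ with $1\le|j|\le R^\varepsilon$ are $\prec R^{-2+3\varepsilon}$. The coefficient $j=0$ is negligible, because $\nu-\frac13{\bf 1}_K$ has mass zero.

In \eqref{eq:frame} the automorphism $\gamma_s$ depends smoothly on $\theta$, and $\chi^t$ is low. So, up to a negligible uniform error, every derivative of $\widetilde e$ is $\prec1$, and the modes $|j|>R^\varepsilon$ are negligible. As $\varepsilon$ is arbitrary, $e\prec R^{-2}$.

Now \eqref{eq:charge} gives $\int\mu_0=0$ and $\sigma=3e_1\kappa+\Op(R^{-2})$. Let $A_\zeta$ be the projection of $c(\zeta_k)^*\cdots c(\zeta_1)^*c(\zeta_1)\cdots c(\zeta_k)$, and put
\[
F_k(\zeta)=\Big(\frac3\pi\Big)^k\omega(A_\zeta),\qquad G_k(\zeta)=\Big(\frac3\pi\Big)^k\omega\Big(\frac13\fb A_\zeta+3e_1\partial_xA_\zeta\Big).
\]
The seminorms of $A_\zeta$ grow polynomially in $\zeta$. So \eqref{eq:almost} and \eqref{eq:seminorm} give \eqref{eq:main} on returning to the original scale.

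The first identity in \eqref{eq:sumrules} is $\int\mu_0=0$. For $t=0$, the value of $L$ gives
\[
-\frac{R^2}6=\int\big(|w|^2-R^2\big)\big(\nu-\tfrac13{\bf 1}_K\big)\,\dd w=4R^2\int\xi\mu_0\,\dd\xi+\Op(R),
\]
which is the second identity. The third follows from the second, since $\int G_1=\frac3\pi(\int\mu_1-e_1)=-\frac3\pi\int\xi\mu_0$. \qed

\section{Discussions}\label{sec:disc}

\subsection{Particles outside the droplet}

We return to the original scale. The expected number of particles outside $K$ is $\frac N3\int_{\CC\setminus K}\rho_n\,\dd A$. In Section \ref{sec:cauchy} we saw that the region at distance $\ge N^{-1/2+\tau}$ from $K$ contributes negligibly. In the remaining layer we use \eqref{eq:main}, the area element $N^{-1/2}(1+\kappa\xi/\sqrt N)\,\dd\xi\,|\dd z_0|$, and $\oint\kappa\,|\dd z_0|=2\pi$. This proves Corollary \ref{cor}, with
\[
c_1=\frac13\int_0^\infty F_1\,\dd\xi,\qquad c_0=\frac{2\pi}3\int_0^\infty(G_1+\xi F_1)\,\dd\xi .
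\]
To see that $c_1>0$, note that $\pi F_1/3$ is a limit of coherent-state expectations of one-particle density matrices of norm $\le1$. It is therefore real analytic. It is also nonnegative and not identically zero.

\subsection{Comparison with \texorpdfstring{$\beta=2$}{beta=2}}

For the functions in \eqref{eq:LR}, the last two integrals in \eqref{eq:sumrules} have the opposite signs. If $F_1\le1/\pi$ held everywhere, the integrand in the second identity would be nonnegative. So the limiting profile at $\beta=6$ exceeds the bulk density somewhere inside the droplet. This is the overshoot, with the dipole moment, predicted in \cite{CFTW,ZW}.

\subsection{What is not proved}

We obtain no closed formulas for $F_k$ and $G_k$. The errors in Theorems \ref{thm2} and \ref{thm3} are smaller than all powers, whereas the bulk errors at $\beta=2$ are known to be exponentially small \cite{LR}. The value $\beta=6$ enters through the gap theorem of \cite{gap}, and the restriction to ellipses enters through \eqref{eq:calogero}. We expect \eqref{eq:main} to hold, with the same functions, for every simply connected droplet with analytic boundary near which $V-|z|^2$ is harmonic.

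\appendix

\section{Proofs of the locality lemmas}

\subsection{Proof of Lemma \ref{lem:local}}

Let $A$ have definite parity, and use graded commutators. Put $D_A(w)=\|[A,c(w)]\|+\|[A,c(w)^*]\|$, and define $D_{A,l}$ in the same way with $c_l$. By the Bargmann description of Schwartz space, one of these decays rapidly if and only if the other does.

Let $\gamma$ be $c_l+c_l^*$ or $i(c_l-c_l^*)$. The map $A\mapsto\frac12(A\pm\gamma A\gamma)$, with the sign of the parity, is a contraction. It deletes the monomials that contain $\gamma$, and it moves $A$ by at most $D_{A,l}$. These maps commute. Composing them over $l\ge k$, or over $l<k$, gives
\[
\dist(A,\cA_k)\le2\sum_{l\ge k}D_{A,l},\qquad \|[B,A]\|\le4\|B\|\sum_{l<k}D_{A,l}\quad(B\in\cA_k).
\]
Also $D_{A,l}\le4\dist(A,\cA_l)$. So an element of the norm closure of $\bigcup\cA_k$ lies in $\cA$ exactly when $D_A$ decays rapidly, with equivalent systems of seminorms.

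Weyl and metaplectic operators preserve Schwartz space, with polynomial bounds for the former. So they act continuously on $\cA$. The action is smooth, since the generators map $\cA_k$ to $\cA_{k+2}$ with norm $\cO(k^2)$. Writing $B\in\cA$ as a telescoping sum of elements of the $\cA_k$, we get
\begin{equation}\label{eq:A}
\|[\tau_wB,A]\|\le C_p(B)\int\av{w-v}^{-p}D_A(v)\,\dd v .
\end{equation}
This gives the decay in (a) for the operator norm. The interpolation inequality $\|X\|_p^2\le C\|X\|\|X\|_{2p}$ extends it to all seminorms.

If $\Phi\in\cA_k$ is Hermitian and kills the vacuum, then $\pm\Phi\le\|\Phi\|\sum_{l<k}c_l^*c_l$. Each $(c_l^*c_l)[1]$ is the number operator. Telescoping gives the norm bound in (b).

For the dynamics we use the Lieb--Robinson argument. Suppose that $\partial_sA_s=i[\Phi_s[1],A_s]$. Transfer the evolution from $A_s$ to $c(w)$. Then $|\partial_sD_{A_s}(w)|$ is bounded by the norms of the commutators of $A_s$ with $\tau_wB_s$ and $\tau_wB_s^*$, where $B_s=[\Phi_s[1],c_0]\in\cA$. By \eqref{eq:A} and Gronwall's lemma, rapid decay of $D_{A_s}$ is preserved. The same bounds hold for spatially truncated interactions and show that their dynamics converge in norm. This proves (b).

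For $H$ itself, the kernel in \eqref{eq:A} can be taken Gaussian. So for $A\in\cA_k$ we get
\[
D_{A_s}(w)\le C\|A\|\,\ee^{C|s|+C\sqrt k-|w|}.
\]
The dynamics is isometric, so by truncation the seminorms of $\ee^{isH}A\ee^{-isH}$ grow polynomially in $s$ for every $A\in\cA$. Write $F(x)=(1+x^2)F_0(x)$. The Fourier transform of $F_0$ is bounded and decays rapidly, and $\ad H$ is continuous on $\cA$. This proves (c). \qed

\subsection{Proof of Lemma \ref{lem:dress}}

Let $F_-$ be smooth, equal to $1$ on $(-\infty,-1/25]$ and to $0$ on $[0,\infty)$. Put $A_-=F_-(\ad H)A$. By the gap, $PA_-=PA(1-P)$ and $A_-P=0$. So we may take for $C_w$ the projection of $[A_-,\tau_wB]$. This proves (a).

Write $H=\Phi[1]$ with $\Phi=2c_0^*c_1^*c_1c_0$. Then $[H,\varrho_0]=\int\tau_v[\Phi,\tau_{-v}\varrho_0]\,\dd v$. Expand the outer $\tau_v$ to first order, with integral remainder. The term of order zero vanishes, because $\Phi$ conserves number. The term of order one is a sum of second derivatives, because $\varrho_0[x]$ and $\varrho_0[y]$ generate translations. So is the remainder. Applying the function $(F(x)-1)/x$ of $\ad H$ gives (b), after taking Hermitian parts and subtracting constants. \qed

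\subsection{Proof of Lemma \ref{lem:GMP}}

In $L^2(\ee^{-|z|^2}\dd z)$ let $b=\bar\partial$, so that $[b,b^*]=1$, and let $P_0$ project onto $\ker b$. We have $bgP_0=(\bar\partial g)P_0$ and $P_0fb^*=P_0\,\partial f$. We also have
\[
1-P_0=b^*(b^*b+1)^{-1}b,\qquad (b^*b+1)^{-1}=1-b^*(b^*b+2)^{-1}b .
\]
Hence
\[
P_0fP_0gP_0=P_0\big(fg-\partial f\,\bar\partial g\big)P_0+P_0\,(\partial^2f)\,(b^*b+2)^{-1}(\bar\partial^2g)\,P_0 .
\]
The kernel of the Landau resolvent $(b^*b+2)^{-1}$ is translation covariant, with a logarithmic singularity and Gaussian decay. This proves the identity in (a) for $\varrho_0$, with $B\in\cA$.

By Lemma \ref{lem:dress}(b), $\varrho[f]=\varrho_0[f]+\sum A_{ab}[\partial_a\partial_bf]$. The commutators between two $A$-terms have the form of the remainder. For $g'=\partial_a\partial_bg$, Taylor's formula for $f$ and an integration by parts give $[\varrho_0[f],A_{ab}[g']]=A_{ab}[\{f,g'\}]$ plus a remainder of the same form. Finally,
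\[
\partial_a\partial_b\{f,g\}-\{\partial_a\partial_bf,g\}-\{f,\partial_a\partial_bg\}
\]
is bilinear in the second derivatives. Adding these terms and projecting each $B$ proves (a).

For linear $q$, (b) follows from \eqref{eq:delta}. For even $q$, the substitution $v\to-v$ gives
\[
2\delta_q\varrho=\int q(v)\,(1-\tau_{-v})[\tau_v\varrho,\varrho]\,\dd v,
\]
and $1-\tau_{-v}=\int_0^1({\rm Re}\,v\;\partial_x+{\rm Im}\,v\;\partial_y)\,\tau_{-uv}\,\dd u$. For a homogeneous cubic $q$, take $f=q$ in (a), integrate by parts, and compare the coefficients of $g(w)$ at $w=0$. The first term vanishes there. In the remainder, $\partial^\alpha q$ is affine and $|\alpha'|=2$, so at least one derivative falls on $\tau_wB$. \qed

\end{document}
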